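\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title{On Moishezon Threefolds Homeomorphic to Fano Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fC}{\mathfrak{C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bs}{Bs}

\begin{document}

\begin{abstract}
We prove that a Moishezon threefold of geometric genus zero which is homeomorphic to a Fano threefold of Picard number $1$ is itself Fano. This covers all seventeen families, and extends results of Koll\'ar, Nakamura and Dorsch on some of the families of index at least $2$.

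The proof rests on an extremal property. If a Moishezon threefold has Picard group $\Z$, negative Kodaira dimension and $c_1^3>0$, then its index and degree occur in Iskovskikh's list. Its third Betti number is at most the one in the list, and equality characterizes the Fano threefolds.
\end{abstract}
\maketitle

\section{Introduction}

A Moishezon threefold with $b_2=1$ need not be projective, even if its anticanonical bundle is big. We show that the topology of a Fano threefold rules this out. Moishezon threefolds are always smooth and compact.

\begin{thm}\label{main}
Let $X$ be a Moishezon threefold with $p_g(X)=0$ that is homeomorphic to a Fano threefold $V$ of Picard number $1$. Then $X$ is a Fano threefold, deformation equivalent to $V$.
\end{thm}

The condition $p_g(X)=0$ holds if $\kappa(X)=-\infty$. It is automatic if $b_3(V)=0$, for instance if $V=V_{22}$. We deduce Theorem~\ref{main} from a numerical statement.

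\begin{thm}\label{betti}
Let $X$ be a Moishezon threefold with $\Pic X\simeq\Z$, $\kappa(X)=-\infty$ and $c_1(X)^3>0$. Then there is a Fano threefold $V$ of Picard number $1$ with the same index and the same degree as $X$, and
\[
b_3(X)\le b_3(V).
\]
Equality holds if and only if $X$ is Fano.
\end{thm}

These results concern the following question, see \cite[Question 1.4]{Dor}.

\begin{que}\label{question}
Must a Moishezon threefold that is homeomorphic to a Fano threefold of Picard number $1$ be a Fano threefold of the same family?
\end{que}

For $\PP^3$ and the quadric the answer is positive by work of Koll\'ar and Nakamura, see \cite[Section 5.3]{Kol} and \cite{Nak87}. In index $2$, Koll\'ar's structure theorem \cite[Theorem 5.3.12]{Kol} applies to the degrees $4$ and $5$, and Nakamura treated the cubic \cite{Nak}. In degree $2$, Dorsch \cite{Dor} bounded $b_3$ under an additional hypothesis on curves of degree zero, which holds for global deformations. To our knowledge there was no result on Question~\ref{question} for the double Veronese cone or for the ten families of index $1$.

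A global deformation of Fano threefolds has big anticanonical bundle. Hence Theorem~\ref{main} contains the main theorem of \cite{Dor} and its analogue for every other family, including the three-dimensional cases of \cite{Siu} and \cite{Hwa}. We do not treat the case $p_g(X)>0$ of Question~\ref{question}. There $K_X$ is trivial or big, and the problem is whether Calabi--Yau threefolds or threefolds of general type with certain invariants exist.

Here is an outline of the proof of Theorem~\ref{betti}. Let $L$ be the big generator of $\Pic X$. If $L$ is nef, then $X$ is a small resolution of a smoothable Fano threefold, and it suffices to compare Euler numbers. Otherwise $|L|$ has a base curve. As in \cite{Kol,Nak,Dor}, we exploit the irreducibility of the members of $|L|$ and aim at a bound for $b_3(X)$. Unlike \cite{Nak,Dor}, we do not determine the base locus. We pass to a projective model and estimate the irregularity of the divisors lost on the way, by a local analysis of their singularities and by the Hodge index theorem.

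If the members of $|L|$ are uniruled, the model comes from a minimal model program, in the manner of Alexeev \cite{Ale} and Mella \cite{Mel}. If they are K3 surfaces, a base curve gives rise to a line or a plane in the anticanonical image. In large degree we project from it to return to uniruled surfaces; compare Takagi's links from points of type $\frac12(1,1,1)$ \cite{Tak}. The last case, where $|L|$ is only a net, leads to a conic bundle.

\section{Notation and preliminary results}

Fano threefolds of Picard number $1$ with given index $r$ and degree $d$ form a single deformation family, and $r^3d\le64$ \cite[\S12.2]{IP}. We write $\eta_2(d)$ for their Hodge number $h^{1,2}$ if $r=2$, and $\eta_1(g)$ if $r=1$ and $d=2g-2$:
\[
\begin{array}{c|ccccc}
d&1&2&3&4&5\\ \hline
\eta_2&21&10&5&2&0
\end{array}
\qquad
\begin{array}{c|cccccccccc}
g&2&3&4&5&6&7&8&9&10&12\\ \hline
\eta_1&52&30&20&14&10&7&5&3&2&0
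\end{array}
\]

For an irreducible surface $\Delta$, let $q(\Delta)$ be the irregularity of a smooth projective model. The genus of a curve means its geometric genus. For a Moishezon threefold $X$ and a normal quasi-projective threefold $Y$ we put
\[
h(X)=\tfrac12 b_3(X),\qquad h(Y)=\tfrac12\dim W_3H^3(Y_{\rm reg},\Q).
\]

\begin{lem}\label{gysin}
Let $X$ be a Moishezon threefold or a normal projective threefold, bimeromorphic to $Y$. Let $\Delta_i$ be the prime divisors of $X$ that do not appear on $Y$. Then $h(X)\le h(Y)+\sum q(\Delta_i)$.
\end{lem}

\begin{proof}
Let $\bar U$ be a smooth compactification of a smooth threefold $U$. By \cite[3.2.17, 8.2.8]{Del}, $W_3H^3(U)$ is the quotient of $H^3(\bar U)$ by the Gysin images of the groups $H^1$ of the resolved boundary divisors. So for $U\subset U'$ we have $h(U)\le h(U')\le h(U)+\sum q(\Delta)$, summed over the divisors in $U'\setminus U$.

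It remains to note that a Moishezon threefold has a quasi-projective open subset $X^\circ$ whose complement has dimension at most $1$, and that $H^3(X)$ injects into $W_3H^3(X^\circ)$.
\end{proof}

\begin{lem}\label{semicont}
Let $(Y_t)$ be a flat projective family of threefolds over a disc. Assume that $Y_0$ has canonical singularities and that $Y_t$ has isolated singularities for $t\ne0$. Then $2h(Y_0)\le\dim IH^3(Y_t)$ for small $t\neq0$.
\end{lem}

\begin{proof}
Let $\psi$ be the perverse sheaf of nearby cycles of the intersection complex, with its monodromy filtration. At a general point of a singular curve of $Y_0$, a transversal slice of the family is a smoothing of a Du Val point. It has a simultaneous resolution after base change, so the monodromy has finite order there. Hence $\operatorname{gr}_j\psi$ has finite support for $j\neq0$. It follows that $\mathbb H^0(\operatorname{gr}_0\psi)$ is a subquotient of $\mathbb H^0(\psi)=IH^3(Y_t)$.

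The perverse sheaf $\operatorname{gr}_0\psi$ is semisimple \cite{Sai}, so it contains the intersection complex of $Y_0$ as a summand. Finally, $IH^3(Y_0)$ maps onto $W_3H^3(Y_{0,\rm reg})$ by the decomposition theorem.
\end{proof}

\begin{lem}\label{ci}
For $g=2,3,4$ respectively, let $Y$ be a complete intersection
\[
(6)\subset\PP(1^4,3),\qquad (2,4)\subset\PP(1^5,2),\qquad (2,3)\subset\PP^5
\]
with canonical singularities, contained in the smooth locus of the ambient space. If $Y$ is singular, then $h(Y)<\eta_1(g)$. If $g=2$ and $Y$ has an equation $y^2=c^2+xf$, with forms $x,c,f$ of degrees $1,3,5$ on $\PP^3$, then $h(Y)\le38$.
\end{lem}

\begin{proof}
The equations that are singular at a given point form an irreducible family, since they are defined by a rank condition on the Jacobian matrix. A general one defines a threefold with a single node. By Lefschetz theory the vanishing cycles are conjugate and span $H^3\ne0$, so they are non-zero. Hence the nodal threefold has $\dim IH^3=2\eta_1(g)-2$.

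A general sextic $c^2+xf$ has $15$ nodes. They form a complete intersection of type $(3,5)$ in a plane and impose $14$ conditions on quintics. By \cite{Cle} the double solid has $\dim IH^3=2(52-14)$. In both cases apply Lemma~\ref{semicont}.
\end{proof}

We use the following known facts.

\begin{thm}\label{known}
Let $Y$ be a projective threefold with terminal singularities.
\begin{enumerate}
\item If $-K_Y$ is ample and Cartier, then $Y$ deforms to a smooth Fano threefold with the same Picard group, index and degree \cite{Nam,JR}.
\item If $Y$ is $\Q$-factorial, $\cN$ is a mobile linear system and $(Y,\cN)$ is terminal, then $\Bs\cN$ is a finite set of smooth points of $Y$, and a general member is smooth and Cartier \cite[Lemma 1.22]{Ale}.
\item An extremal divisorial contraction of $Y$ to a smooth point is a weighted blow-up \cite{Kaw}. In particular its exceptional divisor is rational.
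\item Suppose that $Y$ is $\Q$-factorial, $\rho(Y)=1$ and $-K_Y\equiv(1+\frac1a)N$, where $N$ is ample and Cartier and $a>1$. Then either $Y$ is a smooth quadric and $a=2$, or $Y$ is one of the hypersurfaces
\[
(6)\subset\PP(1,1,2,3,a),\quad (4)\subset\PP(1,1,1,2,a),\quad (3)\subset\PP(1,1,1,1,a),
\]
where $a$ is an integer not exceeding the degree \cite{CF,San}.
\end{enumerate}
\end{thm}

In (4), a quasi-smooth hypersurface of degree $m$ has $h^{2,1}$ equal to the dimension of its Jacobian ring in degree $m-1-a$. So Lemma~\ref{semicont} gives
\begin{equation}\label{qfano}
a\le6,\qquad h(Y)\le 8,4,2,1,0\quad\text{for}\quad a=2,3,4,5,6.
\end{equation}

\section{Results concerning Moishezon threefolds}

From now on, except in the proof of Theorem~\ref{main} and in Section~\ref{example}, $X$ satisfies the hypotheses of Theorem~\ref{betti}. Thus
\[
\Pic X=\Z L,\qquad L\text{ big},\qquad -K_X=rL,\qquad r\ge1,\qquad d=L^3>0.
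\]
We put $\varepsilon=h^1(X,L)$. If $r=1$ we write $d=2g-2$.

\begin{lem}\label{basic}
Every member of $|L|$ is a prime divisor, and only finitely many irreducible curves have $L\cdot C\le0$. Moreover $H^1(kL)=0$ for $k\le0$, $H^2(kL)=0$ for $k\ge-r$, and
\[
h^0(L)=\tfrac1{12}(r+1)(r+2)d+\tfrac2r+1+\varepsilon .
\]
In particular $h^0(L)=g+2+\varepsilon$ if $r=1$, and $h^0(L)=d+2+\varepsilon$ if $r=2$.
\end{lem}

\begin{proof}
The first assertion is clear and the second is \cite[Lemma 3.7]{Dor}. We have $H^1(\OO_X)=0$ because $\Pic X$ is discrete, and $H^2(K_X+aL)=0$ for $a>0$ by \cite[Lemma 5.3.8]{Kol}. The rest is Serre duality and Riemann--Roch.
\end{proof}

\begin{lem}\label{nef}
Theorem~\ref{betti} holds if $L$ is nef.
\end{lem}

\begin{proof}
Apply the base point free theorem, in the form of \cite{Fuj}, on a projective modification of $X$. It yields a bimeromorphic morphism $X\to Y$ such that $L$ is the pull-back of an ample generator of $\Pic Y$. By Lemma~\ref{basic} only finitely many curves are contracted, say $n$. So $Y$ is a Gorenstein terminal Fano threefold, and the non-trivial fibres are trees of smooth rational curves.

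Let $V$ be a smoothing as in Theorem~\ref{known}(1), and let $\mu$ be the sum of the Milnor numbers of $Y$. The Euler numbers satisfy $e(X)=e(V)+\mu+n$. Since $b_1=0$ and $b_2=1$ for both manifolds, $b_3(X)=b_3(V)-\mu-n$. Finally $\mu+n=0$ exactly when $X=Y$.
\end{proof}

If $L$ is not nef, then $|L|$ has a base curve. Theorem~\ref{betti} therefore follows from the next two lemmas, which are proved in Section~\ref{proofs}.

\begin{lem}\label{index2}
If $r\ge2$ and $|L|$ has a base curve, then $r=2$, $d\le3$ and $h(X)<\eta_2(d)$.
\end{lem}

\begin{lem}\label{index1}
If $r=1$ and $|L|$ has a base curve, then $g\le10$ and $h(X)<\eta_1(g)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
The Hodge decomposition and $p_g=0$ give $\chi(\OO_X)=1$ and $\Pic X=\Z L$ with $L$ big. Write $-K_X=rL$ and $d=L^3$, with signs as yet unknown. From $c_1c_2=24$ we get $r\ne0$ and $p_1\cdot L=r^2d-48/r$. Let $r_0,d_0$ be the index and degree of $V$. Rational Pontryagin classes are topological invariants, so
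\[
(d,\ r^2d-48/r)=\pm(d_0,\ r_0^2d_0-48/r_0).
\]
The minus sign gives $r(r_0-r)r_0d_0=48$. The plus sign with $r\ne r_0$ gives $-r(r_0+r)r_0d_0=48$. Both are impossible, because the left sides are at most $r_0^3d_0/4\le16$. So $(r,d)=(r_0,d_0)$, and Theorem~\ref{betti} applies.
\end{proof}

\section{An example}\label{example}

The following construction goes back to Hironaka and Fujiki, see \cite[Examples 5.3.14]{Kol}. Take a smooth curve of type $(3,b)$, $b\ge4$, on a smooth quadric in $\PP^3$. Blow it up, with exceptional divisor $\Delta$, and contract the strict transform of the quadric along the trisecant ruling. On the resulting Moishezon threefold, the class $L=3H-\Delta$ generates the Picard group, and
\[
-K_X=2L,\qquad L^3=6-b,\qquad b_3(X)=4(b-1).
\]
The image of the quadric is a curve of degree $3-b<0$. For $b=4,5$ this shows that Lemma~\ref{index2} is not vacuous. For large $b$ it shows that $b_3$ is unbounded without the hypothesis $c_1^3>0$.

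\section{Proof of the main lemmas}\label{proofs}

Throughout this section $|L|$ has a base curve. Let $\cN\subset|L|$ be a linear system of dimension $s\ge2$. Choose a smooth projective model $\pi\colon W\to X$, with smooth exceptional prime divisors, on which $\cN$ defines a morphism $\Phi_\cN\colon W\to\PP^s$. Let $N$ be the pull-back of the hyperplane class. We blow up $W$ further when convenient.

We call $\cN$ \emph{closed} if $h^0(W,N)=s+1$. Every subsystem of $|L|$ that is the push-forward of a complete system on $W$ is closed. For $\cN=|L|$ we write $\Phi$ and $M$ instead of $\Phi_\cN$ and $N$, and
\[
\pi^*L=M+Z,\qquad \operatorname{supp}Z=\pi^{-1}(\Bs|L|).
\]
A \emph{divisor of $X$} is a prime divisor on $X$, identified with its strict transforms. The other prime divisors on $W$ are called \emph{exceptional}.

We begin with four lemmas that are used in several cases.

\begin{lem}\label{span}
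The image under $\Phi_\cN$ of a divisor of $X$ spans at least a hyperplane. It spans $\PP^s$ unless the divisor belongs to $\cN$. The variety $\Phi_\cN(W)$ is not a curve and lies on no quadric of rank at most $4$.
\end{lem}

\begin{proof}
A divisor of $X$ that is contained in a member of $|L|$ equals this member. This proves all but the last assertion. A quadric of rank $3$ or $4$ would give a relation $s_0s_1=s_2s_3$ between sections of $L$, with $s_0$ proportional to neither $s_2$ nor $s_3$. This is impossible since their divisors are prime.
\end{proof}

Let $C$ be the intersection of two general members of $|L|$, so that $\omega_C=(2-r)L|_C$. The Koszul complex and Lemma~\ref{basic} give
\begin{equation}\label{koszul}
\operatorname{coker}\bigl(H^0(X,kL)\to H^0(C,kL)\bigr)\hookrightarrow H^2(X,(k-2)L)\qquad(k\le1).
\end{equation}

\begin{lem}\label{basecurve}
Every base curve $B$ of $|L|$ is smooth and rational, and $L\cdot B\ge-1-\varepsilon$.
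\end{lem}

\begin{proof}
Sections of $\omega_B\subset\omega_C$ and of its twists vanish on the moving part of $C$. A section of $kL$ on $X$ with $k\le1$ that vanishes on the moving part restricts to zero on $C$. For $k=1$ this holds because a general linear section of $\Phi(W)$ of codimension $2$ spans the linear subspace.

Now \eqref{koszul} with $k=2-r$ gives $H^0(\omega_B)=0$. With $k=1-r$ it gives $h^0(\omega_B\otimes L^{-1})\le h^2(K_X-L)=\varepsilon$.
\end{proof}

\begin{lem}\label{member}
Let $\Delta\in|L|$ be covered by rational curves that are contracted by $\Phi$. Then $q(\Delta)\le6+\varepsilon$ if $r=1$, and $q(\Delta)\le2+\varepsilon$ if $r=2$.
\end{lem}

\begin{proof}
Assume $q(\Delta)>0$, and let $\tilde\Delta$ be the minimal resolution of the normalization. Then $K_{\tilde\Delta}=(1-r)L-\fC$ with $\fC\ge0$. The given curves are the fibres $f$ of the ruling of $\tilde\Delta$. Since $L\cdot f\ge1$, we have $\fC\cdot f\le3-r$, and $f$ meets the base locus. So there is a horizontal curve $G\subset\tilde\Delta$ that maps into $\Bs|L|$. Its coefficient $c$ in $\fC$ is at most $3-r$. It suffices to bound the genus of $G$.

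Suppose that $G$ maps to a point $x$, and blow up to make $G$ smooth. By Grauert--Riemenschneider vanishing, every $1$-form on $G$ is the residue of a $2$-form, defined over a neighbourhood of $x$, with a simple pole along $G$. This form equals $u\omega_0$, where $u\in\OO_{\Delta,x}$ and $\omega_0$ generates $\omega_\Delta$. Now $\omega_0$ has a pole of order $c$ along $G$. If $c\le1$, the residue depends only on $u(x)$, so $g(G)\le1$. If $c=2$, then $u\in\mathfrak m_x$ and the residue depends only on $u$ modulo $\mathfrak m_x^2$, so $g(G)\le3$.

Suppose that $G$ maps onto a base curve $B\simeq\PP^1$, necessarily with degree at least $2$. Put $e=L\cdot B$ and $n=\deg N_B^\vee=2-re$. A general transversal slice of $\Delta$ is a plane curve germ. At least two of its branches $\beta$ belong to $G$, and for these
\[
c=2\delta(\beta)+\sum_{\beta'\ne\beta}\beta\cdot\beta'.
\]
So the germ is a node or, if $r=1$, possibly an ordinary triple point or a tacnode.

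For an ordinary $m$-fold point, the tangent cone is a section of $S^mN_B^\vee\otimes L$. Its discriminant has degree $m(m-1)n+2(m-1)e$, and this bounds the ramification of the normalization of $G$ over $B$. Hence $g(G)\le1-(r-1)e$ for $m=2$, and $g(G)\le5-e$ for $m=3$.

For a tacnode, the tangent cone is a non-zero section of $U^2\otimes L$ for a line subbundle $U\subset N_B^\vee$. So $u=\deg U\ge-e/2$. After blowing up $B$, the strict transform of $\Delta$ has nodes along the section $B_1$ defined by $U$. It has degree $e+2(n-u)$ on $B_1$, and $\deg N_{B_1}^\vee=u$. The new discriminant has degree $4n-2u+2e\le8-e$, so $g(G)\le3-e/2$.

In all cases we conclude by Lemma~\ref{basecurve}.
\end{proof}

\begin{lem}\label{big}
If $\cN$ is closed and $s\ge3$, then $N$ is big.
\end{lem}

\begin{proof}
Otherwise we may assume that $N$ is the pull-back of a free and big divisor $H$ under a fibration $W\to T$ onto a smooth surface. Here $q(T)=p_g(T)=0$, so a general member of $|H|$ has genus $h^0(K_T+H)$.

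Suppose that this genus is at least $2$. Pulling back twisted $2$-forms gives a subsheaf of rank one of $\Omega^2_X\otimes L=T_X\otimes L^{1-r}$ with two independent sections. So there is a non-zero map $L^j\to T_X$ with $j\ge r$, tangent to a general fibre $A$. Vector fields on a reduced curve lift to its normalization. Hence $A$ is rational and $rL\cdot A\le2$. But $A$ meets the exceptional locus, because $L\cdot A>0=N\cdot A$. So $rL\cdot A=2+K_{W/X}\cdot A>2$, a contradiction.

Thus the genus is at most $1$, and $H^2\le s$ by Riemann--Roch. Projecting from $s-3$ general points, we get a subsystem of $|L|$ whose image is a quadric or a cubic surface in $\PP^3$. Such a surface has a plane section consisting of lines. The corresponding member of $|L|$ maps into a line, against Lemma~\ref{span}.
\end{proof}

\subsection{Systems of uniruled surfaces}

\begin{prop}\label{uniruled}
Let $\cN$ be closed, with $s\ge3$ and $h^0(K_W+N)=0$. Put $\gamma=h^0(K_W+2N)$, and assume $r=1$ if $\gamma>0$.
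\begin{enumerate}
\item If $\gamma=0$, then $\Phi_\cN$ is birational onto $\PP^3$ or onto a smooth quadric $Q^3$.
\item If $\gamma=1$, then $s\le6$. Let $\Delta\in|L|$ be the push-forward of the member of $|K_W+2N|$. Either $h(X)\le\eta_2(s-1)$, or $\Delta$ is covered by rational curves contracted by $\Phi_\cN$ and $h(X)\le\eta_2(s-1)+q(\Delta)$.
\item If $\gamma\ge2$, then $s\le8$ and $h(X)<\eta_1(s+2)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{big}, two general members of $|N|$ meet in a smooth irreducible curve $A$. Kawamata--Viehweg vanishing and $H^1(\OO_W)=H^2(\OO_W)=0$ show that $g(A)=\gamma$ and $h^0(A,N)=s-1$. If $\gamma=0$, then $N^3=s-2$, so $\Phi_\cN$ is birational onto a threefold of minimal degree. Apart from $\PP^3$ and $Q^3$, these lie on quadrics of rank at most $4$. This proves (1). From now on $\gamma\ge1$.

\smallskip\noindent\emph{The minimal model program.}
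Let $Y_0$ be a minimal model of $W$ over $\PP^s$. On $Y_0$ the divisor $N$ is free, and $K+\lambda N$ is nef for large $\lambda$. Continue with the $K$-minimal model program with scaling of $N$. It ends with a Mori fibre space $\varphi\colon Y\to T$ and a number $\tau>0$ such that $K_Y+\tau N_Y$ is nef and $\varphi$-trivial. No step is $(K+\tau N)$-positive. So $(Y,\tau\cN)$ is canonical and $K_W+\tau N$ is pseudo-effective.

If $K_W+N$ were pseudo-effective, a multiple of it would have a section \cite[Theorem D]{BCHM}. As $K_W+N$ is linearly equivalent to an exceptional divisor, this divisor would be effective, contrary to our assumption. Hence $\tau>1$. Also $\tau\le2$ since $\gamma\ge1$.

It follows that the pair formed with $\cN$ is terminal at every step. By Theorem~\ref{known}(2), $N$ stays nef and Cartier. The steps after $Y_0$ are $N$-positive. So none of them is a flip, and each contracts a divisor to a base point. By Theorem~\ref{known}(3) these divisors are rational.

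The divisors contracted by $W\dashrightarrow Y_0$ are fixed components of $|K_W+2N|$, and they are covered by $N$-trivial rational curves. This system pushes forward into $|L|$. So no divisor of $X$ is among them if $\gamma\ge2$, and only $\Delta$ can be if $\gamma=1$. By Lemma~\ref{gysin}, it remains to prove the bounds on $s$ together with
\[
h(Y)\le\eta_2(s-1)\ \text{ if }\gamma=1,\qquad h(Y)<\eta_1(s+2)\ \text{ if }\gamma\ge2.
\]

If $\gamma=1$, then $N^3=s-1$ and $(K_W+2N)\cdot N^2=0$. On a common resolution
\[
0\le(K_Y+\tau N_Y)\cdot N^2\le(K_W+\tau N)\cdot N^2=(\tau-2)N^3 .
\]
So $\tau=2$, and the nef and effective divisor $K_Y+2N_Y$ is trivial.

Let $S\subset Y$ be a general member of $\cN$. It is smooth.

\smallskip\noindent\emph{The case $\dim T=2$.}
Here $N_Y$ has degree $1$ on the fibres. So $\varphi$ is a $\PP^1$-bundle outside finitely many fibres, which are curves. Since $q(T)=0$, we get $h(Y)=0$.

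If $\gamma\ge2$, the map given by $|K_W+2N|$ factors through $T$, so $\gamma\le3$ by Lemma~\ref{big}. A general member of this system contains a divisor of $X$ whose image under $\Phi_\cN$ is a surface of degree at most $2\gamma-2\le4$. Lemma~\ref{span} gives $s\le6$.

If $\gamma=1$, then $Y$ is Gorenstein and hence $T$ is smooth. The map $S\to T$ is birational and $N_Y|_S=-K_S$, so $T$ is rational. Take a general curve $\ell$ in a free system on $T$ with $-K_T\cdot\ell\le3$. Then $N_Y^2\cdot\varphi^*\ell\le3$, and Lemma~\ref{span} gives $s\le5$.

\smallskip\noindent\emph{The case $T=\PP^1$.}
For a general fibre $F$, the pair $(F,N_Y)$ is $(\PP^2,\OO(2))$ or a smooth quadric with its hyperplane class. Lemma~\ref{span} gives $s\le6$ and $s\le4$ respectively.

The map $S\to T$ is a ruling, so the relative section ring of the relatively ample divisor $N_Y|_S$ is generated in degree one. Since $R^1\varphi_*\OO(mN_Y)=0$ for $m\ge0$, the same holds for $N_Y$. Thus $N_Y+mF$ is very ample for large $m$. Its general member is ruled over $T$, so it meets every fibre in rational curves. Therefore every component of a fibre has $q=0$.

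If $F=\PP^2$, Lemma~\ref{gysin} now gives $h(Y)=0$. Otherwise $Y$ is a divisor of class $2\xi+cF$ in $\PP(\varphi_*\OO(N_Y))$, where $\xi$ is the tautological class. Put $e=\deg\varphi_*\OO(N_Y)$. Then
\[
N_Y^3=2e+c,\qquad K_Y+2N_Y\sim kF,\qquad k=e+c-2.
\]
As $(Y,2\cN)$ is canonical, $|kF|$ gives a subsystem of $|L|$. Hence $k=\gamma-1\le1$. The discriminant has degree $2e+4c=12+6k-2N_Y^3$. By Lemma~\ref{gysin}, $h(Y)$ is at most the genus of the double cover of $T$ parametrizing the rulings of the fibres. So $h(Y)\le4+3k$, which suffices because $s\le4$.

\smallskip\noindent\emph{The case $\dim T=0$.}
Let $\gamma=1$. If $(Y,N_Y)=(\PP^3,\OO(2))$, then $h(Y)=0$, and Lemma~\ref{span} for a general plane gives $s\le6$. Otherwise $Y$ has a smoothing of index $2$ and degree $N_Y^3\ge s-1$. Then $s\le6$, and $h(Y)\le\eta_2(s-1)$ by Lemma~\ref{semicont}.

Let $\gamma\ge2$. Then $\tau=1+1/a$ with $a>1$, and \eqref{qfano} applies. The divisor $-(K_Y+N_Y)$ is ample, while $K_X+L=0$. So some divisor $\Delta'$ of $X$ is contracted on $Y$, necessarily to a base point $p$. Let $b$ be the multiplicity of $\cN|_S$ at $p$. Consider the blow-up of $p$ with weights $(1,1,b)$, where the equation of $S$ has weight $b$. It has discrepancy $b+1$, and $\cN$ has order $b$ along it. Hence $b+1\ge\tau b$, that is, $b\le a$.

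The fibre over $p$ of the graph of $Y\dashrightarrow\PP^s$ has pure dimension $2$. Its degree is at most the multiplicity $b$ at $p$ of the intersection of two general members. So $\Phi_\cN(\Delta')$ spans at most a $\PP^{b+1}$, and $s\le a+2$ by Lemma~\ref{span}. Now \eqref{qfano} gives $s\le8$ and $h(Y)<\eta_1(s+2)$.
\end{proof}

\subsection{The uniruled case}
We prove Lemmas~\ref{index2} and~\ref{index1} when $s=\dim|L|\ge3$ and $h^0(K_W+M)=0$. The second condition is automatic for $r\ge2$, and the first one for $r\ge3$. We apply Proposition~\ref{uniruled} to $|L|$.

Let $r=1$, so that $g=s-1-\varepsilon$. If $\gamma\ge2$, we are done. If $\gamma=1$, then Lemma~\ref{member} and $\varepsilon\le s-3$ give
\[
h(X)\le16,12,10,9\quad\text{for}\quad s=3,4,5,6,
\]
which is less than $\eta_1(s-1)\le\eta_1(g)$.

Let $r\ge2$. The exceptional divisor $K_{W/X}-rZ\sim K_W+rM$ has a negative coefficient along the blow-up of a base curve. So $h^0(K_W+rM)=0$, and in particular $\gamma=0$.

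We may thus assume that $\Phi$ is birational onto $Y=\PP^3$ or $Y=Q^3$. Let $\iota\in\{4,3\}$ be the index and $\mu\in\{1,2\}$ the degree of $Y$. Since $K_W+\iota M$ is effective, $r<\iota$. For $r=3$ this forces $h^0(L)=4$, whereas Lemma~\ref{basic} gives $h^0(L)\ge5$. Hence $r\le2$. Moreover $g\le s-1$ if $r=1$, and $d\le s-1$ if $r=2$.

Let $\Delta_i\in|a_iL|$ be the divisors of $X$ contracted by $\Phi$, and let $k_i$ be their discrepancies over $Y$. Comparing canonical classes gives
\begin{equation}\label{ram}
\sum a_ik_i=\iota-r .
\end{equation}
By Lemma~\ref{span} each $\Gamma_i=\Phi(\Delta_i)$ is a curve of degree $\delta_i\ge2$. By Lemma~\ref{gysin}, $h(X)\le\sum q(\Delta_i)$.

Suppose that all $a_i=1$. For $r=1$, Lemma~\ref{member} gives $h(X)\le18$. For $r=2$ it gives $h(X)\le2(4-d)$ if $Y=\PP^3$, and $h(X)\le5-d$ if $Y=Q^3$. These bounds suffice.

Suppose that $a_1\ge2$. By \eqref{ram} all $k_i=1$. So $\Delta_i$ is obtained by blowing up $\Gamma_i$, and $q(\Delta_i)=g(\Gamma_i)$. The curve $\Gamma_1$ spans $\PP^s$.

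Let $m_i$ be the multiplicity of $\Phi_*Z\in|\OO_Y(z)|$ along $\Gamma_i$. Pushing $\Phi^*\Phi_*Z$ forward to $X$ gives $z=\sum a_im_i$. The equation of $\Delta_1$ is a rational section of $\OO_Y(a_1)$ with divisor supported on $\Phi_*Z$. As it vanishes along $\Delta_1$, we have $m_1\ge1$.

A general $\tilde S\in|M|$ dominates the blow-up of a hyperplane section of $Y$ in its $\sum\delta_i$ points on the curves $\Gamma_i$. On $\tilde S$ we have $(\pi^*L)^2=d$. By the Hodge index theorem, the self-intersection does not decrease under push-forward to this blow-up. Hence
\begin{equation}\label{hodge}
d\le\mu\Bigl(1+\sum a_im_i\Bigr)^2-\sum\delta_im_i^2 .
\end{equation}

If there is only one $\Delta_i$, then $\delta_1\le(\mu(1+a_1m_1)^2-d)/m_1^2\le\mu(1+a_1)^2-d$. Castelnuovo's bound gives the following table.
\[
\begin{array}{cccc|ccc}
Y&r&a_1&d&\delta_1\le&g(\Gamma_1)\le&\eta_r\\ \hline
\PP^3&2&2&1&8&9&21\\
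\PP^3&2&2&2&7&6&10\\
\PP^3&1&3&2&14&36&52\\
Q^3&1&2&2&16&30&52\\
Q^3&1&2&4&14&22&30
\end{array}
\]
Otherwise $Y=\PP^3$, $r=1$, $d=2$ and $(a_1,a_2)=(2,1)$. Maximizing \eqref{hodge} over $m_2$ gives
\[
2+\delta_1m_1^2\le\frac{\delta_2}{\delta_2-1}(1+2m_1)^2 .
\]
If $\delta_2=2$, then $q(\Delta_2)=0$ and $\delta_1\le16$, so $h(X)\le49$. If $\delta_2\ge3$, then $\delta_1\le11$, and $h(X)\le20+6$ by Lemma~\ref{member}. Both bounds are less than $52$. \qed

\subsection{The K3 case}
We finish the proof of Lemma~\ref{index1}. What is left is the case where $r=1$ and
\[
K_W+M\sim R:=K_{W/X}-Z\ge0 .
\]
Write $\dim|L|=g'+1$, so that $g'\ge g$. It suffices to show that $g'\le10$ and $h(X)<\eta_1(g')$.

Let $S\in|L|$ be general, with strict transform $\tilde S\in|M|$. Since $K_{\tilde S}=R|_{\tilde S}\ge0$, the surface $S$ is normal with Du Val singularities. Its minimal resolution $\bar S$ is a K3 surface, and $R|_{\tilde S}$ is exceptional over $\bar S$. The system $|L|$ restricts to a complete system on $\bar S$. Its mobile part $\bar M$ is free \cite{SD} and pulls back to $M|_{\tilde S}$. By Lemma~\ref{big}, $\bar M^2=2g'-2$. Every curve $\ell\subset\bar S$ that maps into $\Bs|L|$ is a fixed component. So $h^0(\bar M+\ell)=h^0(\bar M)$, and Riemann--Roch gives
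\begin{equation}\label{fixed}
\bar M\cdot\ell\le1 .
\end{equation}

Fix a base curve $B$. Exactly one curve $\bar B\subset\tilde S$ dominates $B$, and it lies on a component $E$ of $Z$. The components of $E\cap\tilde S$ move in one family covering $E$, so they all dominate $B$. Hence $E\cap\tilde S=\bar B$, and $E$ does not occur in $R$. Put $\beta=M^2\cdot E\in\{0,1\}$. Then $\Phi(E)$ is a line if $\beta=0$, and a plane if $\beta=1$.

\begin{lem}\label{contracted}
If $\Phi$ contracts a divisor $\Delta$ of $X$, then $g'=2$. Moreover $\Phi(\Delta)$ lies in a plane that is the birational image of an exceptional divisor.
\end{lem}

\begin{proof}
A general contracted curve in $\Delta$ has positive $L$-degree, so it meets $Z$. Hence $\Phi(\Delta)\subset\Phi(Z_0)$ for a connected component $Z_0$ of $\operatorname{supp}Z$. Since $S$ is normal, $Z_0\cap\tilde S$ is connected. By \eqref{fixed}, a general hyperplane section of $\Phi(Z_0)$ is therefore empty, a point, or a connected union of lines. So $\Phi(Z_0)$ is a point, a line, or a union of planes. Each of these planes is the birational image of a component of $Z$, again by \eqref{fixed}. Now apply Lemma~\ref{span}.
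\end{proof}

\smallskip\noindent\emph{The case $g'\ge5$.}
Let $\cN$ be the closed system given by $|M-E|$. It has dimension $s=g'-1-\beta\ge3$. Since $E$ does not occur in $R$, we have $h^0(K_W+N)=0$, and Proposition~\ref{uniruled} applies. If $\gamma\ge2$ we are done, because $g'\le s+2$.

Let $\gamma\le1$. If $\gamma=1$, put $\iota=2$ and let $\Delta_1=\Delta$ be as in the proposition. If $\gamma=0$, let $\iota$ be the index of the image, and let $\Delta_i$ be the divisors of $X$ contracted by $\Phi_\cN$. In both cases $\sum\Delta_i$ is contained in the member of $|K_W+\iota N|$, and it has at most $\iota-1$ terms.

The system $\cN$ restricts isomorphically to the complete system $|\bar M-\bar B|$ on $\bar S$. So $N|_{\tilde S}$ is the pull-back of a free divisor $\bar N$ with $\bar N^2=2s-2$. Since $\bar M^2=2s+2\beta$, the Hodge index theorem gives $\bar M\cdot\bar N\ge2s-1+\beta$. Put $\delta_i=M\cdot N\cdot\Delta_i$. Then
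\[
\sum\delta_i\le M\cdot N\cdot(K_W+\iota N)\le\iota(2s-2)-(2s-1+\beta).
\]
By Lemma~\ref{contracted}, $M$ is big on $\Delta_i$. So $\Delta_i\cap\tilde S$ is an irreducible curve of genus at least $q(\Delta_i)$. The Hodge index theorem on $\bar S$ now gives
\[
q(\Delta_i)\le1+\frac{\delta_i^2}{4s-4},\qquad\text{and}\qquad q(\Delta_i)=0\ \text{ if }\delta_i=0 .
\]

For $\gamma=0$ the possibilities are $(s,\beta)=(3,1),(4,0),(4,1)$. We get $\sum\delta_i\le10,11,10$ and $h(X)\le13,11,9$, while $\eta_1(g')=14,14,10$.

For $\gamma=1$ we get $q(\Delta)\le s-1-\beta$, hence $h(X)\le\eta_2(s-1)+s-1-\beta$. For $\beta=1$ and $s=3,4,5,6$ this bound is $11,7,5,4$, while $\eta_1(g')=14,10,7,5$. For $\beta=0$ and $s=4,5,6$ it is $8,6,5$, while $\eta_1(g')=14,10,7$.

\smallskip\noindent\emph{The case $g'\le4$.}
Let $Y=\operatorname{Proj}\bigoplus_mH^0(W,mM)$. The morphism $W\to Y$ contracts $R$. So $Y$ is a Gorenstein Fano threefold with canonical singularities, and $|-K_Y|$ is free. Its anticanonical ring is Cohen--Macaulay, and the quotient by two general linear forms is the canonical ring of a smooth curve of genus $g'$. For $g'=4$ this curve is not hyperelliptic, since otherwise $\Phi(W)$ would have minimal degree, against Lemma~\ref{span}. Hence $Y$ is a complete intersection as in Lemma~\ref{ci}.

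Moreover $Y$ is singular: either $E$ is a crepant divisor over it, or $Y$ contains a surface of degree $1$. So $h(Y)<\eta_1(g')$. By Lemma~\ref{gysin} we are done unless $\Phi$ contracts some divisors $\Delta_i$ of $X$.

In that case $g'=2$. Let $\Delta$ be one of these divisors, and let $\{x=0\}$ be the plane of Lemma~\ref{contracted}. Then $\Delta$ is the member of $|L|$ defined by $x$, and $Y$ has an equation $y^2=c^2+xf$. In particular $h(Y)\le38$. The divisor $\Delta$ is crepant over $Y$, so $\Gamma=\Phi(\Delta)$ is a singular curve of the branch sextic.

The curve $\Gamma$ is not a line. It is not a conic either: an irreducible quadric containing it would give a section of $2L$ divisible by $x$, hence a quadratic relation on $\Phi(W)=\PP^3$. So $\deg\Gamma\ge3$, and there are two possibilities.
\begin{itemize}
\item If $x$ divides $c$, we may take $c=0$. Then $\Gamma$ is a reduced component of the quintic $x=f=0$, and $Y$ has transversal type $A_1$ along $\Gamma$.
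\item Otherwise $\Gamma$ is the cubic $x=c=0$. The equation $(y-c)(y+c)=xf$ shows that the transversal type is $A_n$. The two planes $x=y\pm c=0$ mark the two ends of the exceptional chain.
\end{itemize}
In both cases the monodromy fixes every exceptional curve, so $q(\Delta)=g(\Gamma)$.

The curves $\Gamma_i=\Phi(\Delta_i)$ are distinct. Their total degree is at most $15$, the maximal number of singular points of a reduced plane sextic. If one of them is a quintic, the branch surface has only one plane component, and the other $\Gamma_i$ are cubics. If none is, then $g(\Gamma_i)\le\frac34\deg\Gamma_i$ for all $i$. In either case $\sum g(\Gamma_i)\le11$, and $h(X)\le49<52$. \qed

\subsection{The conic bundle case}
We finish the proof of Lemma~\ref{index2}. What is left is the case $r=2$, $h^0(L)=3$. Here $d=1$ and $\varepsilon=0$, and we have to show that $h(X)\le20$. Let $s_0,s_1,s_2$ be a basis of $H^0(L)$.

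\smallskip\noindent\emph{The general fibre.}
Let $A_i$ be the components of a general fibre of $\Phi\colon W\to\PP^2$. By \eqref{koszul}, $h^0(\OO_C)=h^0(C,L)=1$. The trace map embeds $\bigoplus H^0(A_i,K_{A_i}+jL)$ into $H^0(C,jL)$, as sections supported on the moving part. Taking $j=0$ shows that the $A_i$ are rational. Then $2L\cdot A_i=2+K_{W/X}\cdot A_i>2$. Taking $j=1$ shows that there is only one component $A$, and that
\[
L\cdot A=Z\cdot A=K_{W/X}\cdot A=2 .
\]
Consider the exceptional divisors that dominate $\PP^2$. Their coefficients $(z,k)$ in $Z$ and $K_{W/X}$ are positive. Hence
\begin{equation}\label{horizontal}
\text{all have $(z,k)=(1,1)$, or there is only one and it has $(z,k)=(2,2)$.}
\end{equation}

\smallskip\noindent\emph{Special curves.}
Let $c\subset\PP^2$ be an irreducible curve. A component of the fibre over a general point of $c$ is called \emph{inner} if it lies in a divisor of $X$. There is at least one inner component. We call $c$ \emph{special} if there are at least two, and we put
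\[
h_c=\sum_{\Phi(\Delta)=c}q(\Delta)-g(c),
\]
where $\Delta$ runs over divisors of $X$. If $c$ is not special, then $h_c=0$. We claim that
\begin{equation}\label{sum}
h(X)\le\sum_{c\text{ special}}h_c .
\end{equation}
Indeed, if $\Phi$ is smooth over an affine open set $U$, then $W_3H^3(\Phi^{-1}U)=0$. So $H^3(W)$ is spanned by Gysin images from vertical divisors. Under the surjection $H^3(W)\to H^3(X)$, those from exceptional divisors map to zero. For each $c$, the group $H^1$ of its normalization gives $2g(c)$ independent relations among the remaining ones, because $H^3(\PP^2)=0$. This proves \eqref{sum}.

\smallskip\noindent\emph{A general member.}
Let $S\in|L|$ correspond to a general line $\ell$. On $\Phi^{-1}(\ell)$, successively contract the $(-1)$-curves that map to points both in $\ell$ and in $X$. We get a ruled surface $\bar S\to\ell$ and a morphism $\nu\colon\bar S\to S$, with
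\[
K_{\bar S}=-L-\fC .
\]
Here $\fC$ is the image of $Z-K_{W/X}$. It is vertical by \eqref{horizontal}. It is effective by the effectivity of the conductor and the negativity lemma.

An inner component $f$ of a reducible fibre has $L\cdot f\ge1$, $\fC\cdot f\ge0$ and $K_{\bar S}\cdot f\ge-1$. So it is a $(-1)$-curve with $L\cdot f=1$. Contract $\bar S$ to a Hirzebruch surface, starting with one such $f$ in every fibre over a special curve. The image of $L$ is $-K-mA$ with $m\ge0$, which has square at most $8$. Since $L^2=1$ on $\bar S$,
\begin{equation}\label{seven}
\sum_{c\text{ special}}\deg c\le7 .
\end{equation}
If $c$ is a line, then $h_c\le2$ by Lemma~\ref{member}.

Let $\mathfrak c=\nu_*\OO(-\fC)\subset\OO_S$. By Grauert--Riemenschneider vanishing, $H^1(\bar S,-\fC)=H^1(S,\mathfrak c)$. Since $H^1(\OO_S)=0$, the map $H^0(\OO_S/\mathfrak c)\to H^0(\OO_{\fC})$ is onto. So distinct connected components of $\fC$ have disjoint images in $S$.

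Now let $c$ be special of degree $a\ge2$. Suppose that a fibre component over $c$ that is not inner dominates a curve in $X$. Then so do components of $a$ different fibres of $\bar S$. They all lie in the conductor, contrary to what we just saw. Hence the components that are not inner are contracted by $\nu$. From $L\cdot A=-K_{\bar S}\cdot A=2$ we conclude that the fibres of $\bar S$ over $c$ are reduced chains. The two ends $f_1,f_2$ are inner, and the other components are $(-2)$-curves.

Let $f$ be one of the ends. The base ideal has order $L\cdot f=1$ on $f$. So $f$ meets $\Bs|L|$ in one point $x$, and $\Phi(f)$ is obtained by evaluating $ds_0,ds_1,ds_2$ on the tangent vector of $f$ at $x$. If $x$ did not vary with $f$, these differentials would be independent, as $c$ is not a line. The blow-up of $x$ would then dominate $\PP^2$ with $(z,k)=(1,2)$, against \eqref{horizontal}.

So $x$ is a general point of a base curve $B$. Along a dense open subset of $B$, the base ideal has the form $(u,v^b)$ in local coordinates, with $b\ge1$. At every point of this subset, the equation of a general $S$ is one of two generators of the ideal. Hence $\Phi|_S$ is a morphism near $x$.

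\smallskip\noindent\emph{Special curves with $b=1$.}
Here $S$ is smooth at $x$, so $\nu$ is an isomorphism over $x$, and the fibre is $f_1+f_2$. The double cover of $c$ that parametrizes $f_1,f_2$ is the residue of the Brauer class of the generic fibre of $\Phi$. If it splits, then $h_c=g(c)$. This is at most $2a$ for $a\le6$, and at most $15$ for $a=7$.

Suppose that it does not split. Over a curve $c'$ that is not special, the inner component has multiplicity one. Otherwise $c'(s_0,s_1,s_2)$ would be a proper power, and the general fibre of $\Phi$ would be disconnected. So the Brauer class ramifies only along special curves. By \cite[\S3]{AM}, the double cover of the normalization of $c$ branches only over singular points of their union. By \eqref{seven} it has at most $2(p_a(c)-g(c))+a(7-a)$ branch points. Hence
\[
h_c\le p_a(c)-1+\tfrac12a(7-a)=2a .
\]

\smallskip\noindent\emph{Special curves with $b\ge2$.}
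The differentials $ds_i|_B$ are sections of $U\otimes L$ for a line subbundle $U\subset N_B^\vee$. They define a map $B\to\PP^2$ with image $c$. So $c$ is rational, and with $e=L\cdot B\ge-1$ we have $a\le\deg U+e$.

On $S$, the curve $B$ meets the fibres over all $a$ points of $c\cap\ell$, so it is horizontal. Its strict transform lies on the last of the $b$ blow-ups that resolve $(u,v^b)$, and this divisor has $(z,k)=(b,b)$. By \eqref{horizontal}, $b=2$, and $B$ and $c$ are unique. The point $x$ is a node of $S$, and the fibre is $f_1+G+f_2$.

Let $X_1$ be the blow-up of $B$, with exceptional divisor $E_1$, and let $B_1\subset E_1$ be the section defined by $U$. The curves $G$ are fibres of $E_1\to B$. We have
\[
\deg N_B^\vee=2-2e,\qquad \deg N^\vee_{B_1}=\deg U,\qquad (L-E_1)\cdot B_1=2-e-\deg U .
\]
The exceptional divisor of the blow-up of $B_1$ dominates $\PP^2$. It does so by a net of sections of self-intersection $4-2e-\deg U$, whose fixed components are fibres. Hence $\deg U\le3-2e$, and $a\le3-e\le4$.

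Let $\Delta\in|aL|$ be defined by $c(s_0,s_1,s_2)$. If $\Delta$ is reducible, then $h_c=0$. Assume that it is irreducible. Since $G$ has multiplicity one in the fibre, $\Delta$ has multiplicity $a+1$ along $B$. Its strict transform cuts out on $E_1$ the curve $(a-1)B_1$, some fibres, and the bisection traced by the points $f_i\cap G$. The genus of this bisection is $q(\Delta)$. The bisection and the fibres are defined by a section of $S^2N_B^\vee\otimes U^{a-1}\otimes L^a$, whose discriminant has degree
\[
2(2-2e)+2(a-1)\deg U+2ae\le6a-2-2ae\le8a-2 .
\]
So $h_c\le4a-2\le2a+6$.

\smallskip\noindent\emph{Conclusion.}
If there is a special curve of degree $7$, then $h(X)\le15$. Otherwise $h_c\le2\deg c$ for all special curves, with at most one exception, where the excess is at most $6$. By \eqref{sum} and \eqref{seven}, $h(X)\le20$. This completes the proof of Lemma~\ref{index2}, and with it the proofs of Theorems~\ref{betti} and~\ref{main}. \qed

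\end{document}
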